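\documentclass{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\bs}{\mathsf{s}}
\newcommand{\keyword}[1]{\textbf{#1}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}

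\title[Rigidity of cluster structures]{Rigidity of Cluster Structures on Moduli Spaces of Local Systems with Stokes Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we determine the isomorphisms between the cluster structures on moduli spaces of $G$-local systems on bordered surfaces, for all simple groups $G$. We allow punctures, and along each boundary component we allow Stokes data given by any positive braid that contains a half twist. For surfaces of negative Euler characteristic with at least five triangles, the cluster structure determines the group, the surface, and the conjugacy classes of the boundary braids. Every isomorphism is composed of a homeomorphism, an isomorphism of Dynkin diagrams, conjugations of the boundary braids, and Weyl group elements at the punctures.

As a consequence, for these surfaces the group of symmetries constructed by Goncharov-Shen is the full cluster modular group. This confirms a conjecture stated by Greenberg-Kaufman-Niemeyer-Wienhard. Along the way we show that, up to the Weyl groups, every cluster variable comes from a polygon in the universal cover.
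\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The cluster algebra attached to $\mathrm{SL}_2$ and a marked surface $S$ remembers $S$. This is known because the algebra can be described completely. With a few small exceptions:
\begin{enumerate}
\item Its cluster variables are the tagged arcs and its clusters are the tagged triangulations \cite{FST}.
\item The surface can be reassembled from the quiver of any triangulation.
\item Every cluster automorphism is a mapping class followed by changes of tags \cite{ASS,BS}.
\end{enumerate}
For a group $G$ of higher rank, the cluster structures of Fock-Goncharov and Goncharov-Shen \cite{FG06,GS19} have no such description. Triangulations account for finitely many quivers in a mutation class which is usually infinite, and little is known about the others.

There are also more symmetries. Goncharov and Shen construct a group $\Gamma_{G,S}$ of cluster automorphisms. It is generated by the mapping class group, the outer automorphisms of $G$, a Weyl group for each puncture and a braid group for each boundary component. Greenberg, Kaufman, Niemeyer and Wienhard lift this action to their noncommutative cluster varieties, and state the conjecture that $\Gamma_{G,S}$ is the entire cluster automorphism group \cite{GKNW}.

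In this paper we prove this conjecture for bordered surfaces that are not too small. We obtain it as a special case of a classification of isomorphisms between the cluster structures on wild character varieties.

\subsection{Stokes surfaces and rigidity}
To see where braids come from, consider the flags at the marked points of a boundary component. Two consecutive flags are transverse, so each reduced word for $w_0$ interpolates between them. The boundary therefore carries a cyclic chain of flags whose type is a power of the half twist $\Delta$ in the braid group $\Br$ of $G$. Nothing forces us to use a power of $\Delta$. Chains of other types $\beta$ describe the Stokes data of more general irregular singularities, see \cite{STWZ,GK}.

A \keyword{Stokes surface} for $G$ is a marked surface with nonempty boundary in which each boundary interval is labelled by a positive braid divisible by $\Delta$. We write $\beta_b$ for the product of the labels around the boundary component $b$. The surface is \keyword{standard} if all labels are equal to $\Delta$. This is the setting of \cite{FG06,GS19,GKNW}. Each Stokes surface has a cluster algebra $\A(S)$, which we take without frozen variables.

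Let $\chi$ be the Euler characteristic of $S$ with its $n$ punctures removed, and let $d$ be the number of boundary intervals. A triangulation has $d-2\chi$ triangles. We call $S$ \keyword{large} if $\chi<0$ and $d-2\chi\geq5$. This holds automatically when $\chi\leq-2$.

A \keyword{geometric isomorphism} of Stokes surfaces consists of an isomorphism $\sigma$ of Dynkin diagrams, an orientation preserving homeomorphism $h$, and for each boundary component $b$ a braid conjugating $\sigma(\beta_b)$ to $\beta'_{h(b)}$, see Definition~\ref{def:geometric}. It induces an isomorphism of cluster algebras. Our main result is the converse.

\begin{theorem}\label{thm:main}
Let $S$ and $S'$ be large Stokes surfaces for simple groups $G$ and $G'$. Every cluster isomorphism $\A(S)\to\A(S')$ is a geometric isomorphism followed by an element of the product of the Weyl groups at the punctures.
\end{theorem}

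\begin{corollary}\label{cor:classification}
The quivers of $S$ and $S'$ are mutation equivalent if and only if there are an isomorphism $\sigma$ of the Dynkin diagrams and an orientation preserving homeomorphism $h$ of the punctured surfaces such that $\sigma(\beta_b)$ is conjugate to $\beta'_{h(b)}$ for every $b$.
\end{corollary}

\begin{corollary}\label{cor:conjecture}
Let $G$ be any simple group and $S$ a large standard surface. Then the cluster modular group of the moduli space of decorated $G$-local systems on $S$ is $\Gamma_{G,S}$.
\end{corollary}

For general labels, the braid group of a boundary component is replaced by the centralizer of $\beta_b$. The resulting groups are analogues of the wild mapping class groups of Boalch \cite{Boa}.

The bound of five triangles cannot be lowered. The twice punctured digon has four triangles, and for $\mathrm{SL}_2$ it has the extra symmetries of the affine diagram $D_4$. We do not treat surfaces without boundary, surfaces with $\chi\geq0$, or boundary braids that do not contain $\Delta$.

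\subsection{Cluster variables and the universal cover}
The proof does not classify the seeds. It rests on the following weaker description of them.

\begin{theorem}\label{thm:local}
Let $S$ be large. Up to the Weyl groups at the punctures, every cluster variable of $\A(S)$ is obtained from a cluster variable of a polygon in the universal cover by restricting it to $\pi_1(S)$-equivariant configurations of flags.
\end{theorem}

A version of this statement for whole seeds allows us to lift any cluster isomorphism to the universal covers. There it matches the boundary lines. On each line, a Poisson bracket computation shows that it is given by a braid.

\subsection{Earlier work}
Cluster modular groups are known for $\mathrm{SL}_2$ and for acyclic quivers \cite{ASS,BS}, and in the affine and doubly extended types \cite{KG}. Fock and Goncharov conjectured a description by braid groups for two small surfaces \cite{FG06}, and Fraser did so for Grassmannians \cite{Fra}. We know of no earlier case of Corollary~\ref{cor:conjecture} in rank at least two. For $\mathrm{SL}_k$, Theorem~\ref{thm:local} is predicted by the conjecture of Fraser-Pylyavskyy that cluster variables are given by tagged tensor diagrams without cycles \cite{FP}.

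Several of our tools have precedents. Scattering diagrams of a quiver and of a cover are compared in \cite{Zhou,MQ,CMQ}, where the special role of punctures is already visible for $\mathrm{SL}_2$. Reddening sequences are used to identify scattering diagrams in \cite{Mou}. The way we shorten supports by braids is modelled on the arguments of Brav-Thomas and Hara-Wemyss for spherical twists \cite{BT,HW}.

\subsection{Structure of the paper}
In Part~\ref{part:structures} we set up the cluster structures. Section~\ref{sec:cluster} recalls general facts, Section~\ref{sec:stokes} introduces Stokes surfaces, and Section~\ref{sec:cover} describes the cluster algebra of the universal cover. In Part~\ref{part:lifting} we lift seeds (Section~\ref{sec:liftseeds}) and isomorphisms (Section~\ref{sec:liftisos}). In Part~\ref{part:rigidity} we study the lifted isomorphism at the cusps and boundary lines (Section~\ref{sec:ends}) and prove Theorem~\ref{thm:main} (Section~\ref{sec:proof}).

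\part{Cluster Structures}\label{part:structures}

\section{Cluster algebras}\label{sec:cluster}
We first fix notation and state the general results that we use.

\subsection{Seeds and gradings}
Let $N=\Z^I$ have basis $(e_i)$ and a skew form $\omega$, so that the initial exchange matrix is $b_{ij}=d_i\,\omega(e_i,e_j)$ with $d_i>0$. We view exchange matrices as weighted quivers. A \keyword{cluster isomorphism} is a ring isomorphism that carries a seed, with its exchange matrix, to a seed. The cluster automorphisms form the \keyword{cluster modular group}. Two cluster variables are \keyword{compatible} if they lie in a common cluster. Adding frozen variables changes neither the set of mutable variables nor their compatibility.

\begin{proposition}[\cite{CL}]\label{prop:CL}\leavevmode
\begin{enumerate}
\item The denominator vector of a noninitial cluster variable is nonnegative. Its $k$-th entry vanishes if and only if the variable is compatible with $x_k$.
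\item Pairwise compatible variables lie in a common cluster.
\item Two seeds are joined by mutations that leave their common variables untouched.
\end{enumerate}
\end{proposition}

Let $N^+$ be the set of nonzero vectors in $N$ with nonnegative entries. The $c$-vectors $c_i\in\pm N^+$ of a seed $t$ form a basis of $N$, and the exchange matrix of $t$ is $d_i\,\omega(c_i,c_j)$. If $c_k$ has sign $\varepsilon$, mutation at $k$ acts by
\begin{equation}\label{eq:cmut}
c_k\mapsto-c_k,\qquad c_j\mapsto c_j+[\varepsilon b_{kj}]_+\,c_k .
\end{equation}
The $g$-vectors $g_j\in\mathrm{Hom}(N,\R)$ satisfy $\langle d_ic_i,g_j\rangle=\delta_{ij}$. They span the \keyword{cluster cone} $\Sigma_t$, and these cones form a fan.

A \keyword{grading} is a real function on the cluster variables for which all exchange relations are homogeneous. Gradings correspond to vectors $m\in N\otimes\R$ in the kernel of $\omega$, where a variable with $g$-vector $g$ has degree $\langle m,g\rangle$.

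\subsection{The scattering diagram}
Consider the completed Lie algebra spanned by symbols $X_m$ for $m\in N^+$, with $[X_m,X_{m'}]=\omega(m,m')X_{m+m'}$. It acts on the variables with principal coefficients by $X_m(x^g)=\langle m,g\rangle\,\hat y^mx^g$, and on the $y$-variables by $X_m(y^{m'})=\omega(m,m')\,y^{m+m'}$. An element of the associated group acts trivially on the $y$-variables exactly when its logarithm is supported on $\ker\omega$. Such an element is central.

For $\theta\in\mathrm{Hom}(N,\R)$, each element $E$ of the group factors uniquely as
\[
E=E_-^\theta\,E_0^\theta\,E_+^\theta ,
\]
where the logarithms of the factors are supported on the $m$ with $\theta(m)$ negative, zero and positive. Put $\Psi(m)=\exp\sum_{l\geq1}(-1)^lX_{lm}/l^2$.

\begin{proposition}[\cite{GHKK,Nak}]\label{prop:scattering}
There is an element $E$, invariant under the symmetries of the initial seed, with the following properties for every seed $t$.
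\begin{enumerate}
\item For $\theta$ in the interior of $\Sigma_t$ we have $E_0^\theta=1$, and $E_t:=E_-^\theta$ does not depend on $\theta$.
\item The cluster variables of $t$ are $E_t(x^{g_i})$, and its $y$-variables are $E_t(y^{c_i})$.
\item If $c_k\in N^+$, then $E_{\mu_kt}=E_t\,\Psi(c_k)^{d_k}$.
\end{enumerate}
\end{proposition}

In particular $E=E_t$ if all $c$-vectors of $t$ are negative. We will also use that cluster variables have positive Laurent expansions \cite{GHKK}. The next lemma detects arrows from $E$.

\begin{lemma}\label{lem:face}
Let $K$ be a set of vertices of a seed $t$ whose $c$-vectors have the same sign and whose weights $d_k$ are all equal to $d$. Put $m_k=\pm c_k\in N^+$. Let $\theta$ lie in the relative interior of the face of $\Sigma_t$ spanned by the $g_i$ with $i\notin K$. Then
\[
\log E_0^\theta=-d\sum_{k\in K}X_{m_k}+\frac d4\sum_{k\in K}X_{2m_k}-\frac{d^2}2\sum_{\{k,l\}\subset K}|\omega(m_k,m_l)|\,X_{m_k+m_l}+\cdots,
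\]
where the remaining terms are indexed by sums of at least three of the $m_k$.
\end{lemma}
\begin{proof}
Write $E=E_tE_t'$. By Proposition~\ref{prop:scattering}(1), $\log E_t'$ is supported on the cone spanned by the $c_i$, and $\log E_t$ on the opposite cone. Suppose the $c_k$ with $k\in K$ are positive. Then no vector in the support of $\log E_t$ is orthogonal to $\theta$. So $\log E_0^\theta$ consists of those terms of $\log E_t'$ that lie in the cone spanned by the $m_k$. The displayed coefficients can therefore be computed with $|K|\leq2$.

For $K=\{k\}$ we have $E_0^\theta=\Psi(m_k)^d$. For $K=\{k,l\}$, assume $b_{kl}\leq0$. By \eqref{eq:cmut}, mutating at $k$ and then at $l$ changes the signs of $c_k$ and $c_l$ one after the other. Thus $E_0^\theta=\Psi(m_k)^d\Psi(m_l)^d$, and we apply the Baker-Campbell-Hausdorff formula. The case of negative $c_k$ is the same, with $E_t$ and $E_t'$ exchanged.
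\end{proof}

\section{Stokes surfaces}\label{sec:stokes}
Let $G$ be a simply connected simple complex group of rank $r$, with opposite Borel subgroups $B=HU$ and $B^-=HU^-$ and Weyl group $W$. We write $\omega_i$ for the fundamental weights and $*=-w_0$ for the opposition involution. A pair of decorated flags in $G/U$ has invariants $\Lambda_i(A,A')$ of weight $(\omega_i,\omega_i^*)$. Signs of such functions play no role in this paper, and we ignore them.

\subsection{Chains of flags}
Let $\bs_i$ be the generators of $\Br$, and $\Br^+$ the positive monoid. On a right $\Br$-torsor $\LL$, put $x\leq y$ if $y\in x\,\Br^+$. This order has meets $x\wedge y$. It is preserved by the automorphisms of $\LL$ and by $x\mapsto x\Delta$.

\begin{definition}
A \keyword{chain} on $\LL$ assigns a flag $B_x$ to each $x\in\LL$, so that $(B_x,B_{x\bs_i})$ is in relative position $s_i$. A \keyword{decorated chain} assigns decorated flags so that $(A_x,A_{x\bs_i})\in G\cdot(U,\overline{s_i}U)$.
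\end{definition}

By \cite{Del}, the flags along one maximal increasing sequence from $x$ to $y$ can be chosen freely, subject to their relative positions. They then determine the chain on the interval $[x,y]$. In particular, a chain is the same as a sequence of consecutively transverse flags $B_{x\Delta^k}$, $k\in\Z$. A decoration at one point extends uniquely to the whole chain.

\begin{lemma}\label{lem:faithful}
Let $\kappa$ be an automorphism of $\LL$. If $B_{\kappa x}=B_x$ for all chains and all $x$, then $\kappa=1$.
\end{lemma}
\begin{proof}
Let $F_x$ be the field of rational functions of the flags $B_y$ with $y\leq x$. It increases strictly with $x$. We claim that $F_x\cap F_y=F_{x\wedge y}$.

First let $x=z\bs_i^{-1}$ and $y=z\bs_j^{-1}$ with $i\neq j$. Given the chain below $x\wedge y$, the flag $B_z$ ranges over an open cell of a flag variety of rank two. The flags $B_x$ and $B_y$ record its projections to the two partial flag varieties. A function that factors through both projections is constant, which proves the claim in this case.

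In general, choose $z\geq x,y$ and use induction on the length of $(x\wedge y)^{-1}z$. We may assume $x\leq z\bs_i^{-1}$ and $y\leq z\bs_j^{-1}$. Put $z'=z\bs_i^{-1}\wedge z\bs_j^{-1}$. A function in $F_x\cap F_y$ lies in $F_{z'}$ by the first case. By induction it lies in $F_{x\wedge z'}$, and then in $F_{x\wedge z'\wedge y}=F_{x\wedge y}$.

The hypothesis gives $F_{\kappa x}=F_x=F_{x\wedge\kappa x}$. Hence $\kappa x=x$.
\end{proof}

\subsection{Markings and geometric isomorphisms}
Let $S$ be a Stokes surface with $\chi<0$. It is connected and oriented, and each boundary component has at least one marked point, called a \keyword{special point}. Let $\pi$ be the fundamental group of $S$ minus its punctures, and let $\tilde S$ be the universal cover. The punctures lift to \keyword{cusps} and the boundary components lift to \keyword{lines}. The group $\pi$ is free and nonabelian. A nontrivial element of $\pi$ stabilizes at most one cusp or line.

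To each line $L$ we attach a torsor $\LL$ that contains the special points of $L$, in such a way that consecutive points differ by the label between them. The group $\pi$ acts on these torsors. The positive generator $\gamma_L$ of the stabilizer of $L$ acts on $\LL\cong\Br$ as left multiplication by the boundary braid.

A \keyword{marking} of $\tilde S$ is a choice of new special points, namely a strictly increasing sequence in each $\LL$ that is cofinal in both directions. It is \keyword{standard} if all its steps are $\Delta$. Standard markings of $\tilde S$ always exist, but need not be $\pi$-invariant. A \keyword{marking of $S$} is a $\pi$-invariant marking which contains on each line a point $x$ with $x\Delta\leq\gamma_Lx$. The cusps and special points are called \keyword{vertices}.

\begin{definition}\label{def:geometric}
A \keyword{geometric map} $\tilde S\to\tilde S'$ consists of
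\begin{enumerate}
\item an isomorphism $\sigma$ of Dynkin diagrams,
\item a lift $\tilde h$ of an orientation preserving homeomorphism $h\colon S\to S'$ that preserves the set of punctures,
\item for each line $L$, a $\sigma$-equivariant bijection from its torsor to the torsor of $\tilde hL$.
\end{enumerate}
It is a \keyword{geometric isomorphism} $S\to S'$ if the bijections in (3) intertwine the actions of $\pi$ and $\pi'$.
\end{definition}

An important example is the \keyword{shift} $\varrho$, given by $\sigma=*$, $\tilde h=\mathrm{id}$ and $x\mapsto x\Delta$. It commutes with $\pi$.

\subsection{Seeds}
Triangulations of $S$ and $\tilde S$ are required to have no self-folded triangles, no triangle with two boundary sides, and finitely many arcs at each special point. In $\tilde S$, no arc of such a triangulation joins two points of one line.

In each triangle we choose an \keyword{apex} $u$, which must be opposite to the boundary side if there is one. We also choose a word for the base $vw$. This is a word for the label if $vw$ is a boundary interval, and a reduced word for $w_0$ if $vw$ is an arc. The word gives decorated flags $A^k$ interpolating between $A_v$ and $A_w$. The variables of the triangle are the $\Lambda_i(A_u,A^k)$, together with the $\Lambda_i(A_v,A_w)$ if $vw$ is an arc. Amalgamating the elementary quivers of all the letters gives a seed, as in \cite{GS19,GKNW}. Each arc carries $r$ of its variables. We call a triangle \keyword{full} if its base is an arc or has a label divisible by $\Delta$.

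We use the following properties of this construction.

\begin{theorem}[\cite{GS19}, and \cite{SW} for arbitrary words]\label{thm:GS}\leavevmode
\begin{enumerate}
\item Changing the apex or the word of a triangle is realized by mutations inside that triangle. Flipping an arc is realized by mutations inside its quadrilateral. Cutting a boundary triangle into two with the same apex does not change the seed. We call these operations \keyword{moves}.
\item The $y$-variables are coordinates on the moduli space of local systems for the adjoint group, with an invariant flag at each puncture and a chain along each boundary component. The coordinate $y_j$ depends only on the flags of the triangles containing $j$. The coordinates inside a union of triangles determine the configuration on it.
\item Let the puncture $p$ be the center of a punctured polygon whose sides are arcs or have label $\Delta$. Let $\delta_{p,i}(x)=\langle\alpha_i^\vee,\wt_p\,x\rangle$, where $\wt_p$ is the weight for rescaling the decoration at $p$. Then
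\[
s_{p,i}\colon x\mapsto x\cdot\mathcal W_{p,i}^{\,\delta_{p,i}(x)}
\]
is a cluster automorphism. Here the potential $\mathcal W_{p,i}$ has weight $-\alpha_i$ at $p$ and weight zero elsewhere. On the moduli space in (2), $s_{p,i}$ changes the invariant flag at $p$ by the reflection $s_i$.
\item Let $S$ be large and standard, with more than one marked point. Let $\DT=\varrho\,\mathbf w_0$, where $\mathbf w_0$ is the longest element of $W^n$. Then in every seed
\begin{equation}\label{eq:DT}
\DT(y_j)=y_j^{-1}F_j/F_j' ,
\end{equation}
where $F_j$ and $F_j'$ are polynomials in the $y$-variables with constant term $1$.
\end{enumerate}
\end{theorem}

With other conventions $\varrho$ is replaced by its inverse in (4), which makes no difference below. Opposite sides of a quadrilateral may be identified in $S$. Two variables identified in this way never occur in different monomials of an exchange relation used for the flip. So the moves are given by the same formulas in $S$ and in all of its covers.

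\begin{proposition}\label{prop:moves}
The seeds associated to all markings and triangulations of $S$ are related by moves. They define a cluster algebra $\A(S)$, on which $W^n$ acts. Geometric isomorphisms induce cluster isomorphisms.
\end{proposition}
\begin{proof}
For a fixed marking, our triangulations are those called taut in \cite{FP}, and they are connected by flips \cite{FP}. If one marking refines another, we cut boundary triangles to get a seed common to both. So it suffices to compare the markings with one special point on each boundary component.

On a line, such a marking is the orbit of a point of $\Xi=\{x\in\LL: x\Delta\leq\gamma_Lx\}$. The orbits of $x$ and $x'$ have a common refinement if $x\leq x'\leq x\Delta$. As in \cite{EM}, the set $\Xi$ is stable under meets and under $x\mapsto x\Delta^{\pm1}$. Given $x,x'\in\Xi$, put $x_j=x\Delta^j\wedge x'$. Then $x_j\leq x_{j+1}\leq x_j\Delta$. Moreover $x_j=x\Delta^j$ for $j\ll0$ and $x_j=x'$ for $j\gg0$. This connects the two markings.

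A geometric isomorphism carries seeds of this kind to seeds of this kind. Finally, after refining the marking, any puncture can be placed in a punctured digon which has a boundary interval with label $\Delta$ as one side. So Theorem~\ref{thm:GS}(3) applies.
\end{proof}

\begin{proposition}\label{prop:DT}
Formula \eqref{eq:DT} holds for every large Stokes surface. Every cluster isomorphism between two large Stokes surfaces intertwines their automorphisms $\DT$.
\end{proposition}
\begin{proof}
Formula \eqref{eq:DT} says that the $c$-vectors of the image of the initial seed are the $-e_j$. If this holds for one initial seed, it holds for all of them, and it determines the automorphism \cite{GS18}. So the second statement follows from the first, and we only need to treat the seed of a triangulation.

The action of $\DT$ on the moduli space commutes with pullback to finite covers. We may therefore prove \eqref{eq:DT} for a given $j$ on a finite cover, and then identify variables.

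Impose on $\pi$ the relations that the cubes of the puncture loops are trivial. The quotient is a free product of cyclic groups. It is residually finite, and the boundary loops have infinite order in it. On the corresponding cover the triangulation is locally finite. By Theorem~\ref{thm:GS}(2), the function $\DT(y_j)$ is determined by finitely many triangles. Choose a finite cover in which these triangles embed and miss a boundary interval of each boundary component.

Now lengthen the labels of these intervals until each boundary braid is a power of $\Delta$. This does not change $\DT(y_j)$. By Proposition~\ref{prop:moves}, our seed has become a seed of a standard surface, and Theorem~\ref{thm:GS}(4) applies.
\end{proof}

\section{The universal cover}\label{sec:cover}
We now describe the cluster algebra of $\tilde S$. It has infinite rank, but each statement about it involves only finitely many mutations.

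\subsection{Unions of triangles}
\begin{lemma}\label{lem:polygon}
Let $P$ be a polygon formed by at least two triangles of a triangulation of $\tilde S$.
\begin{enumerate}
\item Any two triangulations of $P$ in which no diagonal joins two points of one line are related by moves.
\item Suppose that the triangles are full. Then the quiver on the interior vertices of $P$ is mutation equivalent to a connected quiver with the following properties. Each arrow has $|b_{ij}|=1$ or $|b_{ji}|=1$, and filling in the chordless oriented cycles makes the quiver simply connected.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose a vertex lies between two boundary sides. Flip the first diagonal at this vertex repeatedly, until only one diagonal is left there. Then merge the two boundary triangles. Continuing in this way, we reach a polygon without adjacent boundary sides. All of its triangulations are allowed, and they are connected by flips.

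(2) At least two sides of $P$ are arcs. Take them as the left and right sides of a trapezoid. By (1), our quiver is mutation equivalent to the quiver of a double word. The mutable part of this quiver does not change when the first letter is moved from the top to the bottom \cite{SW}. So we reach the quiver of a single positive word, which we may take to contain two reduced words for $w_0$ as disjoint factors.

The vertices of this quiver at level $i$ are the intervals between consecutive occurrences of the letter $i$. They form an oriented path. Two intervals on adjacent levels $i,j$ are joined, from the later to the earlier, when they overlap without being nested. These arrows have the stated weights.

The arrows between levels $i$ and $j$ form a zigzag path $z_1,z_2,\dots$, with one vertex for each interior block of equal letters in the subword in $i$ and $j$. This zigzag has at least one arrow. The path from $z_l$ to $z_{l+2}$ along their level, together with $z_{l+1}$, is a chordless oriented cycle. Filling in these cycles makes the union of the two levels contractible. The claim follows because the Dynkin diagram is a tree.
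\end{proof}

Let $\A(\tilde S)$ be the cluster algebra generated from the seed of a triangulation of $\tilde S$ by finite sequences of mutations. Let $\V$ be its set of cluster variables. They are functions of decorated flags at the cusps and decorated chains on the lines.

\begin{lemma}
The cluster algebra $\A(\tilde S)$ does not depend on the marking or the triangulation. In particular, geometric maps induce cluster isomorphisms.
\end{lemma}
\begin{proof}
Given two choices, we show that any finite union $P$ of triangles of the second appears after finitely many moves on the first. On each line that meets $P$, take special points $x\leq y$ of the first marking that enclose the vertices of $P$. By the procedure in Lemma~\ref{lem:polygon}(1), we can make $[x,y]$ the base of a single triangle. Change its word so that it passes through the vertices of $P$, and cut the triangle at these points. Now apply Lemma~\ref{lem:polygon}(1) to a polygon that contains all vertices of $P$.
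\end{proof}

\subsection{Supports and gradings}\label{sec:supports}
Fix a standard marking of $\tilde S$. A finite set $V$ of at least three vertices spans a polygon. This polygon has the cluster structure of \cite{GS19}, with frozen variables on its sides. We obtain $\A(\tilde S)$ from these by setting the variables on boundary intervals equal to $1$.

The ring $\cO((G/U)^V)^G$ is factorial. Its localization at the side variables is the upper cluster algebra of the polygon \cite{IOS}, and cluster variables are irreducible in this localization \cite{GLS}. Taking $V$ large, we can write each $X\in\V$ as an irreducible invariant $X^\flat$ times a monomial in the variables on boundary intervals.

\begin{definition}
The \keyword{weight} $\wt_vX$ is the weight of $X^\flat$ at the vertex $v$. It is dominant. The \keyword{support} $\supp X$ is the set of vertices where the weight is nonzero. These are the vertices on whose flags $X^\flat$ depends.
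\end{definition}

\begin{lemma}\label{lem:locality}
If $\supp X\subset V$, then $X$ is a cluster variable of the polygon $V$ or a variable on one of its sides.
\end{lemma}
\begin{proof}
Regard $X$ as a cluster variable of a larger polygon, with a triangulation that contains the sides of $V$. The Laurent expansion of $X^\flat$ involves only the variables of $V$ and of its sides.

Suppose that a mutable variable $x_k$ on a side of $V$ occurs in the denominator. By the Laurent phenomenon, the coefficient of the lowest power of $x_k$ is divisible by the exchange binomial of $x_k$. This binomial involves a variable outside $V$, which is impossible. By Proposition~\ref{prop:CL}, $X$ is compatible with all variables of the seed that are not interior to $V$, and the lemma follows.
\end{proof}

The extended exchange matrix of a polygon has full rank, and there are $r|V|$ frozen variables. So its gradings are exactly the functions
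\[
X\mapsto\sum_{v\in V}\langle a_v,\wt_vX\rangle ,
\]
and the real coweights $a_v$ are unique. Thus the gradings of $\A(\tilde S)$ correspond to the families $(a_v)$ with $a_w=-a_v^*$ for consecutive special points $v,w$.

Such a family is an infinitesimal rescaling of the decorations, so it defines $a_x$ at every point $x$ of every torsor. If it vanishes at one point of a line, it vanishes on the whole line. For a cusp $v$ we write $\delta_{v,i}$ for the grading with $a_v=\alpha_i^\vee$ and all other coweights zero.

\subsection{Small sets}
A grading of $\A(S)$ is the same as a $\pi$-invariant grading of $\A(\tilde S)$. We call a set $J$ of vertices of a seed \keyword{small} if no nonzero grading vanishes on all variables of the seed outside $J$.

\begin{lemma}\label{lem:small}
Let $S$ be large.
\begin{enumerate}
\item In a triangulation with at least three full triangles, the set of vertices inside a quadrilateral is small. If $p$ is the center of a punctured digon, a grading that vanishes on all variables of the seed fixed by $s_{p,i}$ is a multiple of $\delta_{p,i}$.
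\item There is a triangulation $T$ of $S$, for its original marking, whose dual graph has no loops or double edges.
\item For a triangle $\tau$ of $T$, let $J_\tau$ be the set of vertices inside the polygon formed by $\tau$ and its neighbors. Then $J_\tau$ is small, and so is every set of two vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that a grading vanishes on a full triangle and its sides. Then $a_v=0$ at the vertices of this triangle. Call an arc mixed if $a_v=0$ at exactly one of its ends. The grading is nonzero on some variable of each mixed arc. Every triangle has zero or two mixed sides, and these are not boundary sides. So the mixed arcs form a union of cycles in the dual graph. If there are no mixed arcs, the grading is zero.

This proves the first claim in (1). In the second, only the two arcs at $p$ can be mixed, so $a_v=0$ away from $p$. The variables on these arcs then force $a_p\in\R\alpha_i^\vee$. The same argument proves (3). Indeed, each of the sets in (3) misses one of the at least five triangles together with its sides, and the arcs that it meets contain no cycle of the dual graph.

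For (2) we construct the dual ribbon graph. The complete graph on four vertices has a ribbon structure of genus $0$ with four faces, and one of genus $1$ with two faces. Replacing a vertex by a triangle adds a face. Joining the midpoints of two edges across two different faces merges these faces and raises the genus. This produces a simple trivalent ribbon graph of every type with $\chi\leq-2$. For $\chi=-1$ we start with the theta graph.

Now, for each boundary interval, subdivide an edge of the corresponding face and attach a leg pointing into that face. If $\chi=-1$ there are at least three legs. We can then subdivide two different edges, which makes the graph simple.
\end{proof}

\part{Lifting to the Universal Cover}\label{part:lifting}

\section{Lifting seeds}\label{sec:liftseeds}
Let $S$ be large. We take the seed $s$ of a triangulation as initial seed, and denote its lift to $\tilde S$ by $\tilde s$.

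\subsection{Periodic seeds}
The group $\pi$ acts freely on the vertices of $\tilde s$, and the orbits are the vertices of $s$. If no arrow joins two vertices of an orbit, we may mutate at all of them at once. A \keyword{periodic seed} is a seed obtained from $\tilde s$ by finitely many such orbit mutations. We write $q$ for the map that identifies the initial variables in each orbit, and also for the induced maps on $c$-vectors and $g$-vectors.

For a periodic seed $\tilde t$, the vectors $q(c)$ form a basis of $N$. Let $C(\tilde t)$ be the dual cone, which is spanned by the vectors $q(g)$. Weights at cusps are dominant, so $C(\tilde t)$ lies in the \keyword{dominant cone}
\[
\D=\{\theta:\ \delta_{p,i}(\theta)\geq0\text{ for all }p,i\}.
\]
The \keyword{root hyperplanes} are the kernels of the gradings $\langle\alpha^\vee,\wt_p\rangle$, for all roots $\alpha$ and punctures $p$. They cut the cluster cones into \keyword{pieces}. If there are no punctures, then $\D$ is the whole space and the pieces are the cluster cones.

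\begin{theorem}\label{thm:lifting}\leavevmode
\begin{enumerate}
\item For every periodic seed $\tilde t$ there is a seed $t$ with $C(\tilde t)=\Sigma_t\cap\D$. The map $q$ sends the variable of $\tilde t$ with $g$-vector $g$ to the cluster monomial of $t$ with $g$-vector $q(g)$.
\item An orbit of $\tilde t$ has no internal arrows if and only if the corresponding facet of $C(\tilde t)$ meets the interior of $\D$.
\item Every piece is a $W^n$-translate of some $C(\tilde t)$.
\end{enumerate}
\end{theorem}

The $g$-vector of any cluster variable spans an extremal ray of some piece. So this theorem implies Theorem~\ref{thm:local}.

\subsection{Scattering diagrams of finite covers}
Let $\hat S\to S$ be a finite Galois cover with group $\Gamma$, possibly branched at the punctures. We mark the objects attached to $\hat S$ with a hat, and again write $q$ for the projection. We have
\[
\omega(qm,qm')=\sum_{\gamma\in\Gamma}\hat\omega(\gamma m,m').
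\]
Hence the map $X_m\mapsto X_{qm}/|\Gamma|$ is a homomorphism on the $\Gamma$-invariant part of the Lie algebra. Let $q_*$ be the induced homomorphism on invariant group elements. It is compatible with the actions on the variables. It carries the factorization at $\hat\theta=\theta\circ q$ to the factorization at $\theta$.

\begin{proposition}\label{prop:compare}
For $\theta$ in the interior of $\D$, we have $q_*(\hat E_-^{\hat\theta})=E_-^\theta$ and $q_*(\hat E_0^{\hat\theta})=E_0^\theta$.
\end{proposition}
\begin{proof}
Refine the marking by adding the point $x\Delta$ for each special point $x$. Every triangulation for this marking has at least five full triangles. By Proposition~\ref{prop:moves} we can join $s$ to $\DT(s)$ by a sequence of seeds $t_a=w_a(s_a)$, where $w_a\in W^n$ and $s_a$ is the seed of such a triangulation. Each step is either a move, or replaces $w_a$ by $w_as_{p,i}$ while $p$ is the center of a punctured digon of $s_a$.

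Lift each $s_a$ to $\hat S$, and let $w_a$ act diagonally at the punctures of $\hat S$. We obtain $\Gamma$-invariant seeds $\hat t_a$ that join $\hat s$ to $\DT(\hat s)$.

By Theorem~\ref{thm:GS}(2) and (3), $q$ sends the $y$-variables of $\hat t_a$ to those of $t_a$. Comparing leading monomials, $q$ sends $c$-vectors to $c$-vectors. By Proposition~\ref{prop:scattering}(2), the element
\[
\zeta_a=q_*(\hat E_{\hat t_a})\,E_{t_a}^{-1}
\]
acts trivially on the $y$-variables. So it is central, and its logarithm is supported on gradings.

Let $J$ be the set of vertices where $t_a$ and $t_{a+1}$ differ, in $S$ or in $\hat S$. By Proposition~\ref{prop:CL}(3), the two seeds are joined by mutations in $J$, and their lifts by mutations over $J$. So $\log(\zeta_{a+1}\zeta_a^{-1})$ is supported on the span of the $c$-vectors of $t_a$ indexed by $J$. In other words, it is supported on gradings that vanish outside $J$. By Lemma~\ref{lem:small}(1), there are no such gradings for a move. For a reflection they are multiples of some $\langle\alpha^\vee,\wt_p\rangle$.

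By Proposition~\ref{prop:DT}, the last seeds of the two sequences have negative $c$-vectors. Therefore $q_*(\hat E)=E\zeta$, where $\log\zeta$ is supported on vectors in $N^+$ that are multiples of gradings $\langle\alpha^\vee,\wt_p\rangle$. Such a vector is positive on the interior of $\Sigma_s\subset\D$, and hence on the interior of $\D$. So $\zeta$ only contributes to the factor $E_+^\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lifting}}
Let $\tilde t$ be a periodic seed. Since $\pi$ is residually finite, we can choose $\hat S$ so that no two vertices at distance at most three are identified, in any of the quivers on the way from $\tilde s$ to $\tilde t$. Then $\tilde t$ descends to a seed $\hat t$ of $\hat S$, without any cancellation of arrows.

Let $\theta$ lie in the interior of $\D$. If it is interior to $C(\tilde t)$, then $\hat\theta$ is interior to $\Sigma_{\hat t}$. So $E_0^\theta=1$ by Proposition~\ref{prop:compare}.

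Next let $\theta$ lie in the relative interior of the facet corresponding to an orbit. The $c$-vectors in this orbit have the same sign and the same image $\pm m$, where $m\in N^+$ is primitive. Lemma~\ref{lem:face} and Proposition~\ref{prop:compare} give
\begin{equation}\label{eq:wall}
\log E_0^\theta=-d\,X_m+\Big(\frac d4-\lambda\Big)X_{2m}+\cdots .
\end{equation}
Here $\lambda\geq0$, and $\lambda=0$ exactly when the orbit has no internal arrows.

We prove (1) and (2) by induction on the number of orbit mutations. Assume that the interior of $C(\tilde t)$ meets the interior of a cluster cone $\Sigma_t$, as it does for $\tilde s$. We have $E_0^\theta\neq1$ on the facets of $\Sigma_t$, so $C(\tilde t)\subset\Sigma_t$. By \eqref{eq:wall}, no facet of $C(\tilde t)$ meets the interior of $\Sigma_t\cap\D$. Hence $C(\tilde t)=\Sigma_t\cap\D$. Proposition~\ref{prop:compare} now gives $q_*(\hat E_{\hat t})=E_t$, which proves the statement about the variables.

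Suppose a facet of $C(\tilde t)$ meets the interior of $\D$. Then it lies in a facet of $\Sigma_t$, where $E_0^\theta$ is a power of $\Psi(m)$. Comparing with \eqref{eq:wall} gives $\lambda=0$. Conversely, suppose the orbit has no internal arrows. Mutating at it gives a cone in $\D$ on the other side of the facet, so the facet meets the interior of $\D$. The interior of the new cone meets the interior of the adjacent cluster cone, and the induction continues.

For (3), note that $W^n$ permutes the cluster cones and the root hyperplanes, and hence the pieces. By the formula in Theorem~\ref{thm:GS}(3), $s_{p,i}$ fixes every cluster monomial of degree zero for $\delta_{p,i}$. So each reflection in $W^n$ fixes all points of the fan that lie on its root hyperplane.

Any two pieces are joined by a sequence of pieces in which neighbors meet in codimension one. If two neighbors meet along a root hyperplane, the reflection exchanges them. Otherwise, if one of them is $C(\tilde t)$, the other is obtained by an orbit mutation, by (2). This proves (3). \qed

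\section{Lifting isomorphisms}\label{sec:liftisos}
We now show that the universal cover can be read off from the quiver.

\begin{lemma}\label{lem:unfold}
Let $\tilde t$ be a periodic seed with $C(\tilde t)=\Sigma_t$, and let $J$ be a small set of vertices of $t$. Then every sequence of mutations in $J$ lifts to a sequence of orbit mutations. At each stage, all arrows between two given orbits in $J$ point in the same direction, and they add up to the corresponding arrow below.
\end{lemma}
\begin{proof}
Let $\theta$ be a relative interior point of the face of $\Sigma_t$ spanned by the $g_i$ with $i\notin J$. No $\delta_{p,i}$ vanishes on this face, since $J$ is small. So $\theta$ is interior to $\D$.

Mutations in $J$ keep this face, and all facets indexed by $J$ contain $\theta$. By Theorem~\ref{thm:lifting}, the mutations lift, and at each stage the two cones agree near $\theta$. Their primitive normals agree, so $c_j=q(c_{\tilde\jmath})$ for $j\in J$. It follows that $b_{kj}=\sum_{\tilde k}b_{\tilde k\tilde\jmath}$ for $j,k\in J$, where $\tilde k$ runs over the orbit $k$. Mutating once more at $k$ and comparing \eqref{eq:cmut} above and below, we find
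\[
\Big[\varepsilon\sum_{\tilde k}b_{\tilde k\tilde\jmath}\Big]_+=\sum_{\tilde k}\big[\varepsilon\,b_{\tilde k\tilde\jmath}\big]_+ .
\]
So no two of the numbers $b_{\tilde k\tilde\jmath}$ have opposite signs.
\end{proof}

\begin{theorem}\label{thm:liftiso}
Let $f\colon\A(S)\to\A(S')$ be a cluster isomorphism of large Stokes surfaces. After composing $f$ with an element of the Weyl groups at the punctures, there are an isomorphism $\varphi\colon\pi\to\pi'$ and a $\varphi$-equivariant cluster isomorphism $\tilde f\colon\A(\tilde S)\to\A(\tilde S')$ with $q\tilde f=fq$.
\end{theorem}
\begin{proof}
Let $s$ be a seed of the triangulation $T$ from Lemma~\ref{lem:small}, and put $t=f(s)$. We identify the quivers of $s$ and $t$ and call them $Q$. Smallness depends only on $Q$.

Suppose that a root hyperplane meets the interior of $\Sigma_t$. Its reflection then permutes the rays of $\Sigma_t$ and fixes a hyperplane, so it is a transposition. It changes the sign of the corresponding grading, which is therefore supported on two vertices. This contradicts Lemma~\ref{lem:small}(3). So $\Sigma_t$ is a piece. By Theorem~\ref{thm:lifting} we may assume that $\Sigma_t=C(\tilde t)$ for a periodic seed $\tilde t$ of $\tilde S'$.

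Let $\tilde Q'$ be the quiver of $\tilde t$. Apply Lemma~\ref{lem:unfold} to the sets of two vertices. It shows that every arrow of $\tilde Q'$ lies over an arrow of $Q$.

We claim that over each $J_\tau$, the quiver $\tilde Q'$ is a disjoint union of copies of $Q|_{J_\tau}$. This property is preserved by orbit mutations in $J_\tau$. So we may replace $Q|_{J_\tau}$ by the quiver from Lemma~\ref{lem:polygon}(2). Each of its arrows has a weight equal to $1$, and by Lemma~\ref{lem:unfold} there is no cancellation. Hence each arrow has exactly one orbit of lifts, and we have a covering of graphs.

Consider a chordless oriented cycle. If its length is at least four, mutation at one of its vertices gives a shorter chordless oriented cycle with the same monodromy. Suppose its length is three and its monodromy is nontrivial. Then mutation at one vertex leaves arrows in both directions between the other two orbits, which contradicts Lemma~\ref{lem:unfold}. So all chordless oriented cycles have trivial monodromy. The claim follows from Lemma~\ref{lem:polygon}(2).

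Every arrow of $Q$ lies in some $J_\tau$, so $\tilde Q'\to Q$ is a Galois covering with group $\pi'$. Let $\tilde Q\to Q$ be the covering given by $\tilde s$. We lift it to a map $\tilde Q\to\tilde Q'$, working outwards along the dual tree of the triangulation of $\tilde S$. By the claim, a lift exists on each set $J_{\tilde\tau}$. For adjacent triangles, these sets meet in the interior of a quadrilateral, which is nonempty and connected by Lemma~\ref{lem:polygon}(2). So the lifts can be matched. A given vertex lies in $J_{\tilde\tau}$ for a subtree of triangles $\tilde\tau$, so the resulting map is well defined.

The map $\tilde Q\to\tilde Q'$ is equivariant for a homomorphism $\varphi\colon\pi\to\pi'$. Mutation preserves connectedness, so $\tilde Q'$ is connected and $\varphi$ is surjective. The same argument for $f^{-1}$ gives a surjection $\pi'\to\pi$. Both groups are free of finite rank, so $\varphi$ is an isomorphism. Hence $\tilde Q\to\tilde Q'$ is an isomorphism of quivers. It defines $\tilde f$, sending $\tilde s$ to $\tilde t$. The identity $q\tilde f=fq$ holds on $\tilde s$ by Theorem~\ref{thm:lifting}(1), and hence everywhere.
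\end{proof}

\part{Rigidity}\label{part:rigidity}

From now on $f$, $\tilde f$ and $\varphi$ are as in Theorem~\ref{thm:liftiso}. Our goal is to show that $\tilde f$ is geometric.

\section{Cusps and boundary lines}\label{sec:ends}

\subsection{Cusps and the shift}
For a line $L$, let $\V_L$ be the set of variables that depend only on the decorated chain on $L$. Given a standard marking $x_k=x_0\Delta^k$ of $L$, we refer to its points by their indices. Let $\V_k\subset\V_L$ be the set of variables supported in the \keyword{ear} $\{k-1,k,k+1\}$. The shift sends $\V_k$ to $\V_{k+1}$.

\begin{lemma}\label{lem:cusps}
There is a $\varphi$-equivariant bijection $\nu$ from the cusps of $\tilde S$ to those of $\tilde S'$ such that $\tilde f$ carries the gradings $\delta_{v,i}$ to the gradings $\delta_{\nu v,j}$.
\end{lemma}
\begin{proof}
Consider a grading $(a_v)$ that is nonnegative on $\V$. Since $a_{k+1}=-a_k^*$, the shift changes the sign of the degree of every variable in $\V_L$. So the grading vanishes on the ears, and $a_v=0$ on all lines. Evaluating on arcs from a line to a cusp $v$, we see that $a_v$ pairs nonnegatively with all fundamental weights.

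Hence the $\delta_{v,i}$ are the primitive integral generators of the extremal rays of the cone of nonnegative gradings. So $\tilde f$ permutes them. The stabilizer of $\delta_{v,i}$ in $\pi$ is the stabilizer of $v$, and this subgroup determines $v$.
\end{proof}

\begin{lemma}\label{lem:shift}
We have $\tilde f\varrho=\varrho\tilde f$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:cusps}, $f$ carries each $\delta_{p,i}$ to some $\delta_{p',j}$. Both $fs_{p,i}f^{-1}$ and $s_{p',j}$ change the sign of $\delta_{p',j}$ and fix the points of the fan on its hyperplane. Take a cluster cone that meets this hyperplane in codimension one. The product of the two involutions preserves this cone and acts trivially on it. So they are equal, and $f$ intertwines the longest elements $\mathbf w_0$. By Proposition~\ref{prop:DT}, it follows that $f\varrho=\varrho f$.

The moves have the same formulas in $S$ and in $\tilde S$, so $q\varrho=\varrho q$. Thus $u=\varrho^{-1}\tilde f^{-1}\varrho\tilde f$ satisfies $qu=q$. Let $X$ be an initial variable. By positivity, $uX$ is a Laurent monomial. By Proposition~\ref{prop:CL}(1), it is again initial. So $u$ is an automorphism of the covering $\tilde Q\to Q$, that is, an element of $\pi$. It commutes with $\pi$, so it is trivial.
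\end{proof}

\begin{lemma}\label{lem:lines}
There is a $\varphi$-equivariant bijection $L\mapsto L'$ of lines with $\tilde f(\V_L)=\V_{L'}$.
\end{lemma}
\begin{proof}
Every element of $\V_L$ is a rational function of the shifts of finitely many variables, namely those of a cluster of the ear at $0$ and of its diagonal. By Lemmas~\ref{lem:cusps} and~\ref{lem:shift}, the supports of the elements of $\tilde f(\V_L)$ contain no cusp and meet only finitely many lines. This finite set of lines is invariant under $\varphi(\gamma_L)$. A nontrivial power of this element stabilizes each of the lines, so there is only one. The same applies to $\tilde f^{-1}$.
\end{proof}

\subsection{Compatible variables on a line}
The following proposition is the source of the braids. It says that compatible variables which overlap in one boundary interval can be separated by an intermediate flag.

\begin{proposition}\label{prop:separate}
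Fix a standard marking of a line $L$. Let $\mathcal X,\mathcal X'\subset\V_L$ be sets of variables with supports in $(-\infty,1]$ and $[0,\infty)$, respectively. Suppose that each element of $\mathcal X$ is compatible with each element of $\mathcal X'$. Then there is a point $z\in\LL$ with $x_0\leq z\leq x_1$ such that the elements of $\mathcal X$ depend only on the chain below $z$, and those of $\mathcal X'$ only on the chain above $z$.
\end{proposition}

We prepare the proof. The configuration $(B_{k-1},A_k,B_{k+1})$ is described by an element of $U$. Let $\cO_k$ be the ring of polynomials in this element. The invariant functions of a decorated chain form the ring $\bigotimes_k\cO_k$. It is graded by the weight for rescaling $A_0$. We have $\mathcal X\subset\cO_{\leq0}:=\bigotimes_{k\leq0}\cO_k$ and $\mathcal X'\subset\cO_{\geq1}:=\bigotimes_{k\geq1}\cO_k$.

Normalize $(A_0,B_1)=(U,B^-)$. For a positive root $\alpha$, choose root vectors $e_\alpha$ and $f_\alpha$ that are dual under the Killing form. Let $\partial_\alpha$ be the derivation of $\cO_{\leq0}$ which moves all flags $B_k$ with $k\leq-1$ by $e_\alpha$. Let $\partial'_\alpha$ be the derivation of $\cO_{\geq1}$ which moves all $B_k$ with $k\geq2$ by $f_\alpha$. These derivations act only on the factors $\cO_0$ and $\cO_1$, respectively.

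\begin{lemma}\label{lem:poisson}
Let $X\in\mathcal X$ and $X'\in\mathcal X'$. Then $\partial_\alpha X\cdot\partial'_\alpha X'=0$ for every positive root $\alpha$.
\end{lemma}
\begin{proof}
Work on a polygon $[-m,m]$ containing both supports, with frozen variables on its sides. We view elements of $\bigotimes\cO_k$ as functions on this polygon that do not depend on the decorations other than $A_0$. This changes $X$ and $X'$ by frozen monomials.

The extended exchange matrix has full rank. So there is a log-canonical Poisson bracket with $\{\log x_i,\log\hat y_k\}=\delta_{ik}/d_k$. It has the same form in every seed \cite{GSV}. Call such a bracket compatible. By Lemma~\ref{lem:locality} and Proposition~\ref{prop:CL}, $X$ and $X'$ lie in a common cluster of the polygon. Hence
\begin{equation}\label{eq:logcan}
\{X,X'\}\in\C\cdot XX'.
\end{equation}
We now compute the bracket of homogeneous elements $Y\in\cO_k$ and $Y'\in\cO_l$ with $k\leq0<l$. Each frozen variable acts through the bracket as a grading, so frozen monomials only contribute multiples of $YY'$.

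Suppose first that $l\geq k+2$. Take a seed containing both ears, and let $x'$ be a variable of the second ear or of its sides. The derivation $\{\,\cdot\,,\log x'\}$ scales the variables of the first ear and kills its $\hat y$-variables. So it is a grading of that ear, and it scales $Y$. Thus $\{\log Y,\,\cdot\,\}$ scales the variables of the second ear. It also kills the $\hat y$-variables of that ear, so it scales $Y'$. We conclude that $\{Y,Y'\}\in\C\cdot YY'$.

Now let $(k,l)=(0,1)$. Our bracket restricts to a compatible bracket on the quadrilateral $[-1,2]$. Two compatible brackets differ by a bivector built from gradings. So, modulo $\C\cdot YY'$, we may use any of them. Normalize the sides $(0,1)$ and $(-1,2)$. The quadrilateral then becomes the open double Bruhat cell of $G$, with
\[
(B_{-1},B_0,B_1,B_2)=(gB,B,B^-,gB^-).
\]
A multiple of the standard Poisson-Lie bracket is compatible \cite{FG06b,GSV}. This bracket is the difference of the left and right actions of $\sum_\alpha e_\alpha\wedge f_\alpha$.

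Here $Y$ is a function of $gB$ and $Y'$ is a function of $gB^-$. So the right action contributes only the term $\sum_\alpha f_\alpha\otimes e_\alpha$. On such functions this term agrees with the right action of the Casimir tensor, which equals its left action. Therefore
\[
\{Y,Y'\}\equiv c\sum_{\alpha>0}\partial_\alpha Y\cdot\partial'_\alpha Y'\pmod{\C\cdot YY'}
\]
for a constant $c\neq0$.

Now expand $\{X,X'\}$ by the Leibniz rule, and grade $\cO_{\leq0}\otimes\cO_{\geq1}$ by the weight of the first factor. The term $c\,\partial_\alpha X\cdot\partial'_\alpha X'$ changes this weight by the root $\alpha$. All other terms preserve it. The lemma follows from \eqref{eq:logcan}.
\end{proof}

\begin{proof}[Proof (of Proposition~\ref{prop:separate})]
Let $\Phi_0$ be the set of positive roots $\alpha$ for which $\partial_\alpha$ does not kill $\mathcal X$. Since $[\partial_\alpha,\partial_\beta]$ is a nonzero multiple of $\partial_{\alpha+\beta}$, the complement of $\Phi_0$ is closed under sums of roots. Let $\Phi_1$ be the closure of $\Phi_0$ under sums of roots. By Lemma~\ref{lem:poisson} and the same commutation relations, $\partial'_\alpha$ kills $\mathcal X'$ for all $\alpha\in\Phi_1$.

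The complement of $\Phi_1$ is closed as well. This is a standard fact, and we recall the argument. Let $\alpha+\beta\in\Phi_1$. We show by induction on the height that $\alpha$ or $\beta$ lies in $\Phi_1$. This is clear if $\alpha+\beta\in\Phi_0$. Otherwise $\alpha+\beta=\gamma_1+\gamma_2$ with $\gamma_i\in\Phi_1$, and after relabelling $(\alpha,\gamma_1)>0$. Either $\alpha=\gamma_1$, or $\eta=\alpha-\gamma_1=\gamma_2-\beta$ is a root. If $\eta>0$, induction applied to $\gamma_2=\beta+\eta$ shows that $\beta$ or $\alpha=\gamma_1+\eta$ lies in $\Phi_1$. If $\eta<0$, we use $\gamma_1=\alpha-\eta$ instead.

So $\Phi_1=\Phi^+\setminus w\Phi^+$ for some $w\in W$ \cite{Kos}. The flag $wBw^{-1}$ is the flag $B_z$ of the chain at a point $z$ between $x_0$ and $x_1$. The elements of $\mathcal X$ are invariant under $U\cap wBw^{-1}$. This group fixes $A_0$ and acts transitively on the possible flags $B_1$ with the given $B_z$. So these elements depend on $B_1$ only through $B_z$. In the same way, the elements of $\mathcal X'$ are invariant under $U^-\cap wBw^{-1}$, and they depend on $B_0$ only through $B_z$.
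\end{proof}

\subsection{Matching the ears}
\begin{proposition}\label{prop:ears}
For every standard marking of $L$ there is a standard marking of $L'$ such that $\tilde f(\V_k)=\V'_k$ for all $k$. Moreover $\tilde f$ matches the variables on the diagonals $(k-1,k+1)$.
\end{proposition}
\begin{proof}
Start with any standard marking of $L'$. The elements of $\V_0$ are rational functions of finitely many of them. So the supports of $\tilde f(\V_0)$ lie in a finite interval $[a,b]$. By Lemma~\ref{lem:shift}, those of $\tilde f(\V_k)$ lie in $[a+k,b+k]$.

Suppose $b-a\geq3$, and put $k=b-a-1\geq2$. The ears at $0$ and $k$ do not overlap, so $\V_0$ and $\V_k$ are compatible. Their images overlap in the interval $[b-1,b]$. Proposition~\ref{prop:separate} gives a point $z$ in this interval, such that $\tilde f(\V_0)$ depends only on the chain below $z$ and $\tilde f(\V_k)$ only on the chain above $z$. Applying $\varrho^{-k}$, we see that $\tilde f(\V_0)$ depends only on the chain between $z\Delta^{-k}$ and $z$. In the standard marking through $z$, its supports lie in an interval of length $b-a-1$. Repeating this and renumbering, we reach $\tilde f(\V_k)\subset\V_k'$ for all $k$.

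By Lemma~\ref{lem:locality}, a maximal compatible subset of $\V_k$ has $\dim U$ elements. It consists of the $r$ variables on the diagonal and a cluster of the ear. So $\dim U\leq\dim U'$, and by symmetry equality holds. Hence $\tilde f$ maps such a subset to a maximal compatible subset of $\V_k'$.

Each of the $\dim U-r$ variables inside the ear is incompatible with some element of $\V_k$. So its image is not on the diagonal. This gives $r'\leq r$, and again equality holds by symmetry. Thus $\tilde f$ matches the diagonals, and sends a cluster of the ear to a cluster of the ear. Since it commutes with mutation, $\tilde f(\V_k)=\V_k'$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
Choose a standard marking on each line of $\tilde S$, and take the markings of $\tilde S'$ given by Proposition~\ref{prop:ears}. Together with Lemma~\ref{lem:cusps}, this gives a bijection $\nu$ from the vertices of $\tilde S$ to those of $\tilde S'$.

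\subsection{The homeomorphism}
\begin{lemma}\label{lem:supp}
We have $\supp\tilde fX=\nu(\supp X)$ for all $X\in\V$. The bijections of cusps and of lines are induced by a lift $\tilde h$ of an orientation preserving homeomorphism with $h_*=\varphi$.
\end{lemma}
\begin{proof}
For cusps, the first statement is Lemma~\ref{lem:cusps}. By Lemma~\ref{lem:locality} and Proposition~\ref{prop:CL}, a special point $k$ lies outside $\supp X$ exactly when $X$ is compatible with the variables on the diagonal $(k-1,k+1)$ and is not a variable inside the ear. By Proposition~\ref{prop:ears}, $\tilde f$ preserves this condition.

The isomorphism $\varphi$ matches the stabilizers of cusps and the stabilizers of lines. By the Dehn-Nielsen-Baer theorem \cite{FM}, it is induced by a homeomorphism. For $X\in\V_L$, the support of $\gamma_L^mX$ tends to $+\infty$ on $L$. So the support of $\varphi(\gamma_L)^m\tilde fX$ tends to $+\infty$ on $L'$. Hence $\varphi(\gamma_L)=\gamma_{L'}$, and $h$ preserves the orientation.
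\end{proof}

In particular $\nu$ preserves the cyclic order of the vertices. By Lemma~\ref{lem:locality}, $\tilde f$ maps the cluster algebra of each polygon $V$ onto that of $\nu V$. It matches the variables on the sides that are arcs.

\subsection{The Dynkin diagram}
Call a finite set of vertices \keyword{sparse} if it contains no two consecutive special points. All sides of a sparse polygon are arcs.

We need one observation about a triangle with apex $u$ and base $vw$. Consider an invariant of weight $\omega_i$ at $u$. Fix a transverse pair $(A_v,A_w)$, and view the invariant as a function of $A_u$. It is then a weight vector in a fundamental representation. So $\wt_v-\wt_w^*$ is a weight of the representation with highest weight $\omega_i^*$. For the variables $\Lambda_i(A_u,A^k)$ this weight is extremal, and every extremal weight occurs for some reduced word. Extremal weight spaces are one-dimensional. Therefore:
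\begin{equation}\label{eq:extremal}
\text{the variable }\Lambda_i(A_u,A^k)\text{ is determined by }\wt_u\text{ and }\wt_v-\wt_w^*
\end{equation}
among all variables with support in $\{u,v,w\}$.

\begin{lemma}\label{lem:sigma}
There is an isomorphism $\sigma$ of Dynkin diagrams such that $\wt_{\nu v}\tilde fX=\sigma(\wt_vX)$ for all variables $X$ with sparse support.
\end{lemma}
\begin{proof}
Let $V$ be sparse with at least four vertices, and let $v\in V$. A grading of the polygon $V$ vanishes on all variables not involving $v$ exactly when $a_u=0$ for all $u\neq v$. By Lemma~\ref{lem:supp}, $\tilde f$ matches these gradings for $v$ and $\nu v$. So $\wt_{\nu v}\tilde fX=\sigma_v(\wt_vX)$ for a linear isomorphism $\sigma_v$.

The variables with support $\{u,v\}$ are the $\Lambda_i(A_u,A_v)$. Hence $\sigma_v$ matches the fundamental weights, and $\sigma_v\circ*=*\circ\sigma_u$ for $u\neq v$. Using three vertices, we see that all $\sigma_v$ are equal to a single map $\sigma$, which commutes with $*$. Any two sparse sets can be enlarged so that they share two vertices, so $\sigma$ does not depend on $V$.

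Apply the observation above to a variable in a sparse triangle with $\wt_v-\wt_w^*=\omega_j-\alpha_j$. We find that $\sigma(\omega_j-\alpha_j)$ is a weight of the representation with highest weight $\sigma\omega_j$. So $\sigma\alpha_j$ is a sum of simple roots. The same holds for $\sigma^{-1}$, so $\sigma\alpha_j$ is a positive multiple of a simple root. Its coefficient at $\sigma\omega_j$ is $2$, so it is the simple root corresponding to $\sigma\omega_j$. Thus $\sigma$ preserves the Cartan matrix.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof (of Theorem~\ref{thm:main})]
The maps $\sigma$ and $\tilde h$, together with the matching of the markings, define a geometric map $\tilde g$. We claim that $\psi=\tilde g^{-1}\tilde f$ is the identity.

The automorphism $\psi$ preserves supports, and it preserves the weights of all variables with sparse support. By \eqref{eq:extremal}, it fixes the variables of every sparse triangle.

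Take a triangulation of $\tilde S$ for our standard marking. A triangle which is not sparse has a boundary interval $vw$ as its base. Let $u$ be its apex. Choose a vertex $z$ on the other side of the arc $uv$ such that $\{z,u,v\}$ is sparse. Consider the gradings of the quadrilateral $\{z,u,v,w\}$ that vanish on the side $vw$, so that $a_w=-a_v^*$. They are determined by their values on the triangle $\{z,u,v\}$, whose variables are fixed. So $\psi$ preserves each of these gradings. Hence it preserves $\wt_u$ and $\wt_v-\wt_w^*$. By \eqref{eq:extremal}, it fixes the variables of the triangle $\{u,v,w\}$. Thus $\psi$ fixes a seed, and $\tilde f=\tilde g$.

It remains to see that the bijections of torsors in $\tilde g$ are equivariant. For $\gamma\in\pi$, the geometric map $\tilde g^{-1}\varphi(\gamma)^{-1}\tilde g\,\gamma$ has trivial diagram automorphism and fixes every cusp and line. It acts on each torsor by an automorphism $\kappa$. It acts trivially on $\A(\tilde S)$, because $\tilde f$ is equivariant. So $\Lambda_i(A_u,A_{\kappa x})=\Lambda_i(A_u,A_x)$ for every point $x$ of the torsor and every vertex $u$ off the line. This gives $B_{\kappa x}=B_x$, and $\kappa=1$ by Lemma~\ref{lem:faithful}.

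Hence $\tilde g$ is a geometric isomorphism. It induces a cluster isomorphism $g\colon\A(S)\to\A(S')$ with $gq=q\tilde g=q\tilde f=fq$. So $f=g$.
\end{proof}

\begin{proof}[Proof (of Corollaries~\ref{cor:classification} and~\ref{cor:conjecture})]
Fix $\sigma$ and $\tilde h$. An equivariant family of bijections of torsors amounts to a braid for each boundary component $b$, conjugating $\sigma(\beta_b)$ to $\beta'_{h(b)}$. Together with Proposition~\ref{prop:moves}, this gives Corollary~\ref{cor:classification}.

Now let $S=S'$ be standard, with $d_b$ special points on $b$. Then $\beta_b=\Delta^{d_b}$, so $h$ preserves the numbers $d_b$. After composing with a mapping class and an outer automorphism, we may assume that $h$ and $\sigma$ are trivial. What remains is an element of the centralizer of $\Delta^{d_b}$ for each $b$. This centralizer is $\Br$ if $d_b$ is even, and the $*$-invariant subgroup of $\Br$ if $d_b$ is odd. It acts by moving the boundary flags along the chain, which is the braid group action of \cite{GS19}.
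\end{proof}

\begin{remark}
The noncommutative cluster variety $\A_{R,S}$ of \cite{GKNW} abelianizes to the cluster variety of the split group of type $R$. Let $S$ be large and standard, and consider a noncommutative quasi-cluster automorphism obtained from mutations and an isomorphism of seeds. By Corollary~\ref{cor:conjecture}, it is the product of an element of the group $\Gamma_{R,S}$ of \cite{GKNW} and an automorphism whose abelianization fixes every mutable variable up to frozen monomials.
\end{remark}

\end{document}
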